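# Symplectic mapping class groups of del Pezzo surfaces and ADE Milnor fibres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the symplectic mapping class group of a monotone del Pezzo surface of degree 1, 2 or 3 is the fundamental group of its algebraic moduli stack. For the cubic surface we determine the full weak homotopy type of the symplectomorphism group. We also prove that the compactly supported symplectic mapping class group of every four-dimensional ADE Milnor fibre is the corresponding Artin group, and that every closed exact Lagrangian in it is Hamiltonian isotopic to a vanishing cycle.

## 1. Introduction

Families of algebraic surfaces produce symplectomorphisms by monodromy. A basic question, discussed in Seidel's lectures [Se1], is whether this accounts exactly for the symplectic mapping class group. The two main test cases are del Pezzo surfaces and Milnor fibres of simple singularities.

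**Previous results.** For monotone del Pezzo surfaces of degree at least 4, the symplectomorphism group is known by work of Gromov, Lalonde–Pinsonnault, Seidel and Evans; see [Ev]. Li, Li and Wu [LLW] studied rational surfaces with $c_1\cdot[\omega]>0$. They proved that the symplectic Torelli group is generated by Dehn twists, and computed it in types A and D. They reduced type E to the monotone surfaces of degrees 3, 2 and 1, and asked whether these groups are even finitely generated.

For an ADE Milnor fibre, the Artin group injects into the symplectic mapping class group, by Khovanov–Seidel [KS] and Brav–Thomas [BT]. Building on work of Seidel, Hind and Evans, Wu [Wu] proved surjectivity and classified Lagrangian spheres in type A. To my knowledge, both problems were open in types D and E.

**New results.** Let $\mathcal M_d$ be the homotopy type of the moduli stack of smooth del Pezzo surfaces of degree $d$. A map of connected spaces is *2-connected* if it is bijective on $\pi_1$ and surjective on $\pi_2$.

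**Theorem A.** *Let $(X,\omega)$ be a monotone del Pezzo surface of degree $d\le 3$. The classifying map*
$$\mathcal M_d\longrightarrow B\mathrm{Symp}(X,\omega)$$
*is a weak equivalence for $d=3$, and is 2-connected for $d=1,2$. In particular $\pi_0\mathrm{Symp}(X,\omega)\cong\pi_1(\mathcal M_d)$.*

This has three consequences.

1. These mapping class groups and their Torelli subgroups are finitely presented. Together with the reduction in [LLW], this answers the question asked there. For the cubic surface, an explicit presentation is given in [Lo].
2. The Hamiltonian group of the cubic surface is weakly contractible, because $\mathcal M_3$ is aspherical [ACT].
3. Every Lagrangian sphere in $X$ is Hamiltonian isotopic to an algebraic vanishing cycle. Indeed, its class is a root, so it is the image of a vanishing cycle under a symplectomorphism [BLW, Cor. 1.2].

Now let $W$ be the completed Milnor fibre of an ADE surface singularity. Let $L_1,\dots,L_n$ be its standard vanishing cycles and $\mathrm{Br}$ its Artin group. The monodromy $\rho:\mathrm{Br}\to\pi_0\mathrm{Symp}_c(W)$ sends the generators to the Dehn twists in the $L_i$.

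**Theorem B.** *For every ADE type:*

1. *The homomorphism $\rho$ is an isomorphism.*
2. *Every closed connected exact Lagrangian in $W$ is Hamiltonian isotopic to the image of $L_1$ under a word in these Dehn twists.*

We do not determine the full homotopy type in degrees 1 and 2, or for the Milnor fibres.

**Method.** We compare almost complex structures with configurations of points, in the spirit of Wu's ball-swapping and of [AKP]. In type E, forgetting a point is generally not a fibration, and the incidence theorems of projective geometry fail for pseudoholomorphic curves. We use Lefschetz-type arguments to show that these failures do not affect the mapping class group.

## 2. Tools

### 2.1. Taming forms

All families are smooth. An almost complex structure is *tame* if some symplectic form tames it. A family of tame structures has a family of taming forms, by a partition of unity on the base. We use positivity of intersections, adjunction, Gromov compactness and automatic transversality as in [MS, We].

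An *exceptional class*, respectively a *conic class*, is the class of an embedded symplectic sphere of square $-1$, respectively $0$. For every tame structure in the same deformation class, it is represented by a stable curve. In the conic case the curve can be required to pass through any given point.

Two almost complex structures that agree on the ambient tangent bundle along a compact submanifold can be interpolated in a thin neighbourhood of it. The change is $C^0$-small, so it preserves taming, and nothing changes where the two already agree. In this way we can make a family standard near a family of points or of embedded holomorphic spheres.

**Lemma 2.1.** *(a) If a tame $J$ is integrable near $p$, its complex blow-up at $p$ is tame.*

*(b) Let $\omega$ tame $J$. Let $e$ be a sphere with a neighbourhood biholomorphic to a neighbourhood of the zero section in $\mathcal O(-k)$, where $k=1,2$. Then the contraction of $e$, which is an orbifold if $k=2$, has a taming form equal to $\omega$ outside a small neighbourhood of $e$.*

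*Proof.* (a) The pulled-back form is nonnegative on complex lines and vanishes only on those tangent to the exceptional curve $e$. Add a small multiple of a curvature form of $\mathcal O(-e)$ that is supported near $e$ and positive on $e$.

(b) Let $z\in\mathbb C^2$ be the coordinate on the contraction and $q$ the bundle projection to $e$. The form $\kappa=q^*(\omega|_e)+dd^c|z|^{2k}$ is Kähler near $e$. Off $e$ it equals $dd^c\psi$, where $\psi\to-\infty$ along $e$.

Write $\omega-\kappa=d\beta$ with $\beta$ vanishing at the points of $e$. Choose a cutoff $\chi$ that is $0$ near $e$ and $1$ outside a small neighbourhood, with $|d\chi|\le\varepsilon/\mathrm{dist}(\cdot,e)$. For small $\varepsilon$, the form
$$\kappa+d(\chi\beta)=(1-\chi)\kappa+\chi\omega+d\chi\wedge\beta$$
tames $J$. Finally, near $e$ replace $\psi$ by a regularised maximum of $\psi$ and $|z|^2-N$, with $N$ large. ∎

**Lemma 2.2.** *Let $J$ be tame on a rational surface and let $F$ be a conic class. Suppose every component $B$ of every stable curve of class $F$ satisfies $c_1(B)>0$ or $F\cdot B\ge0$. Then $F$ is Poincaré dual to a closed form $\eta_F$ with $\eta_F(v,Jv)\ge0$ for all $v$.*

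*Proof.* A simple sphere with $c_1(B)>0$ is exceptional or has $B^2\ge0$. In both cases $F\cdot B\ge0$, by positivity for a generic structure or by the light cone lemma. Since $F^2=0$, every component therefore has $F\cdot B=0$. So either $B^2<0$ or $B$ is proportional to $F$.

There are only countably many curves of negative square. Through a point outside them we obtain a sphere of class $F$, which is embedded by adjunction. A neighbourhood of it is foliated by $J$-spheres. Pull back a nonnegative bump form from the leaf space. ∎

### 2.2. Two topological lemmas

Call a subset of a manifold *negligible* if it lies in a countable union of submanifolds of codimension at least two.

In this subsection, $T\to Q$ is a submersion of connected manifolds with connected nonempty fibres $T_b$. We assume it is a topological fibre bundle outside a closed negligible set $\Delta\subset Q$. We write $T_U$ for the preimage of $U$. The first lemma is a version of [No, Lemma 1.5].

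**Lemma 2.3.** *For $c\notin\Delta$, the sequence $\pi_1(T_c)\to\pi_1(T)\to\pi_1(Q)\to1$ is exact.*

*Proof.* Loops can be moved off $T_\Delta$, so the image of $\pi_1(T_c)$ is normal. The associated covering is trivial on the fibres over $Q\setminus\Delta$. It is trivial on all fibres, since a loop in a fibre can be pushed into nearby fibres. Hence it descends to $Q$. Surjectivity follows from connectedness of the fibres. ∎

**Lemma 2.4.** *Assume that $Q$ is contractible and $\Delta$ is a submanifold of codimension two. Suppose each point of $\Delta$ has a neighbourhood $U$, a path-connected space $G$, and a map $U\times G\to T$ over $U$ such that $\pi_1(G)\to\pi_1(T_c)$ is onto for $c\in U\setminus\Delta$. Then $T_c\to T$ is 2-connected for $c\notin\Delta$.*

*Proof.* First let $U$ be a small ball meeting $\Delta$ in a linear subspace, and put $\pi=\pi_1(T_c)$. A point of $G$ gives a section over $U$. Since loops in $G$ generate $\pi$, we have
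$$\pi_1(T_{U\setminus\Delta})=\pi\times\mathbb Z.$$
The second factor is generated by a meridian of the connected submanifold $T_{U\cap\Delta}$. Hence $\pi_1(T_U)=\pi$.

Use tildes for preimages in the universal cover of $T_U$. The surjectivity hypothesis shows that $\widetilde T_{U\cap\Delta}$ is connected. Thus $H_2(\widetilde T_U,\widetilde T_{U\setminus\Delta})=\mathbb Z$, and this group maps isomorphically to $H_1(\widetilde T_{U\setminus\Delta})=\mathbb Z$. Together with the Wang sequence, this shows that $H_2(\widetilde T_c)\to H_2(\widetilde T_U)$ is onto. Both conclusions are clear for balls that miss $\Delta$.

These two kinds of balls form a basis of $Q$. By [DI, §4], their poset has nerve equivalent to $Q$, hence contractible, and $T\simeq\operatorname{hocolim}_U T_U$. All maps in this diagram are equivalences of fundamental groupoids. Therefore $\pi_1(T)=\pi$.

Now $\widetilde T$ is the homotopy colimit of the simply connected spaces $\widetilde T_U$. Its homology spectral sequence shows that $H_2(\widetilde T)$ is generated by the images of the $H_2(\widetilde T_U)$. These images all equal that of $H_2(\widetilde T_c)$, because $Q\setminus\Delta$ is connected. The Hurewicz theorem finishes the proof. ∎

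## 3. Del Pezzo surfaces

### 3.1. A model for the classifying space

Let $X_n=\mathbb{CP}^2\# n\overline{\mathbb{CP}}{}^2$ with $4\le n\le8$. Put $K=-3H+\sum E_i$ and $d=9-n$. For every symplectic form with canonical class $K$, the exceptional and conic classes are the same as on a del Pezzo surface [LL].

Let $\mathcal J_n$ be the space of tame structures with canonical class $K$ for which every nonconstant sphere has $c_1>0$.

**Lemma 3.1.** *A structure with canonical class $K$ lies in $\mathcal J_n$ if and only if it is tamed by a form of class $-K$.*

*Proof.* One direction is clear. Let $\omega$ tame $J\in\mathcal J_n$. The conic classes span $H_2(X_n;\mathbb R)$, and their sum is a positive multiple of $-K$. So for large $N$ we can write $-NK-[\omega]=\sum t_FF$ with all $t_F>0$. By Lemma 2.2, the form $N^{-1}(\omega+\sum t_F\eta_F)$ tames $J$. ∎

Let $B_n$ be the homotopy quotient of $\mathcal J_n$ by the homologically trivial diffeomorphisms. It classifies families of such structures with marked homology. Let $M_n$ be the moduli space of marked del Pezzo surfaces, that is, of $n$ ordered points in general position in $\mathbb{CP}^2$ modulo $\mathrm{PGL}_3$. Its universal family defines a map $M_n\to B_n$.

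**Theorem 3.2.** *The map $M_n\to B_n$ is a weak equivalence for $n\le6$. For $n=7,8$ the space $B_n$ is connected and the map is 2-connected.*

This implies Theorem A. By Lemma 3.1, the space of pairs $(\omega,J)$ with $[\omega]=-K$ and $\omega$ taming $J$ is weakly equivalent both to $\mathcal J_n$ and to the space of monotone forms with canonical class $K$. By Moser's theorem, each component of $B_n$ is therefore the classifying space of a group of homologically trivial symplectomorphisms. The map in Theorem A is obtained from $M_n\to B_n$ by taking homotopy quotients by the Weyl group.

We use induction on $n$. The space $M_4$ is a point. The space $B_4$ is weakly contractible, by uniqueness of the monotone form [Mc] and the computation of Seidel and Evans [Ev].

### 3.2. Blowing up one point

Let $n\le7$ and $J\in\mathcal J_n$. Each exceptional class has a unique representative, which is embedded and depends smoothly on $J$. We call these curves *lines*.

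For $n=7$, a genus zero stable curve of class $-K$ has one of two forms:

- a pair of lines $E$ and $-K-E$, with intersection number two;
- a simple sphere with exactly one singular point, which is a node or an ordinary cusp.

Let $R_J$ be the set of singular points of the images of these curves. Since $K^2=2$, a point is singular on at most one of them. If such a point lies on a line $E$, then the curve contains $E$, because $-K\cdot E=1$.

Let $\Sigma_J$ be the union of the lines, together with $R_J$ when $n=7$.

Suppose a simple sphere $A$ has $a=c_1(A)$ and a point of multiplicity $m\ge a$. Adjunction and the Hodge index inequality give
$$a^2-2\le m(m-1)+a-2\le A^2\le a^2/d .$$
So either $A$ is a line, or $d=2$, $A=-K$ and $m=2$. Consequently, **if $J$ is integrable near $p$, its blow-up at $p$ lies in $\mathcal J_{n+1}$ exactly when $p\notin\Sigma_J$.**

The condition $p\notin\Sigma_J$ is open, even for the $C^{0,1/2}$ topology on $J$. Gromov compactness holds in that topology [IS2], with $C^1$ convergence away from nodes, and so a limit of singular points is a singular point of the limit curve.

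Let $\mathcal T_n\to B_n$ be the homotopy quotient of $\{(J,p):p\notin\Sigma_J\}$. Its pull-back to $M_n$ is the forgetful map $M_{n+1}\to M_n$.

**Lemma 3.3.** *If $M_{n+1}\to\mathcal T_n$ is $k$-connected, so is $M_{n+1}\to B_{n+1}$.*

*Proof.* Take a family in $\mathcal J_{n+1}$ over a disc of dimension at most $k$, pulled back from $M_{n+1}$ near the boundary. Make it standard near the line $E_{n+1}$, with no change near the boundary, and contract that line. The result is tame by Lemma 2.1, and is a family on $X_n$ by the classification of rational symplectic manifolds. Taking proper transforms shows that it lies in $\mathcal J_n$ and that the image point avoids $\Sigma_J$.

By hypothesis, this pointed family is homotopic in $\mathcal T_n$, relative to the boundary, to one coming from $M_{n+1}$. Make the structures in the homotopy integrable near the marked point, without changing the ends or the boundary. This is a change of size $O(\varepsilon)$ on a ball of radius $\varepsilon$, with bounded first derivatives, so it stays in $\mathcal T_n$. Blowing up gives the required homotopy. ∎

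### 3.3. Local triviality of $\Sigma_J$

Call a point *degenerate* if three lines pass through it or two lines are tangent there. The intersection numbers of the lines exclude such points for $n\le5$. For $n=6,7$, a general del Pezzo surface has none.

The set $R_J$ need not be $J$-holomorphic, so the following statement requires an argument.

**Proposition 3.4.** *Let $(J_b)_{b\in Q}$ be a family in $\mathcal J_n$, and let $p$ be nondegenerate for $J_{b_0}$. Near $(b_0,p)$, the family of pairs $(X_n,\Sigma_{J_b})$ is topologically trivial over $Q$. The local model is a union of at most three complex lines through the origin of $\mathbb C^2$.*

*Proof.* Away from $R_J$ this follows from transversality of the lines. So let $n=7$, and let $p$ be a singular point of an anticanonical curve.

*Transverse double points.* Let $u$ be the stable map onto this curve. If the curve is reducible, take the stable map whose domain node maps to the *other* intersection point.

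By Gromov compactness, all points of $R_{J_b}$ near $p$ come from stable maps near $u$. To see this in the reducible case, note that an irreducible curve near the other stable map has its only singular point far from $p$.

The components of $u$ are regular by automatic transversality. The gluing theorem ([MS, Ch. 10], [Sik]) parametrises the nearby stable maps homeomorphically as $u_{b,t}$, with $t$ in a disc. In the reducible case, the reducible curves are those with $t=0$.

Near $p$, the curve $u_{b,t}$ has two transverse branches $P_{b,t}$ and $P'_{b,t}$, which vary continuously in $C^1$. For $t\ne t'$, the intersections $P_{b,t}\cap P'_{b,t'}$ and $P'_{b,t}\cap P_{b,t'}$ already contribute $K^2=2$. Hence
$$P_{b,t}\cap P_{b,t'}=P'_{b,t}\cap P'_{b,t'}=\emptyset .$$
The map $(b,t,t')\mapsto(b,\,P_{b,t}\cap P'_{b,t'})$ is therefore injective, and it is a chart by invariance of domain. In this chart $R_{J_b}$ is $\{t=t'\}$. The two lines, if present, are $\{t=0\}$ and $\{t'=0\}$.

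*Cusps.* No line passes through $p$. Let the sphere $u$ have its cusp at $z=0$. Its normal line bundle has degree $-1$, so $u$ is regular [IS1, We]. The kernel of the linearised operator has real dimension eight. It consists of the fields $du(v)$, where $v$ is a meromorphic vector field with at most a simple pole at $0$.

Nearby curves thus form a smooth family $u_{b,t}$ whose $t$-derivative at $u$ is $t\mapsto du(tz^{-1}\partial_z)$. In suitable coordinates $u(z)=(z^2,z^3)+O(|z|^4)$, and this derivative is $t(2,3z)+O(|t||z|^2)$.

The equation $\partial_zu_{b,t}(z)=0$ has invertible linearisation in $(z,t)$. So for each nearby $b$ there is a unique nearby cuspidal curve. Put it at $t=0$ and make the same normalisations, smoothly in $b$. Then
$$u_{b,t}(z)=(z^2+2t,\;z^3+3tz)+O(|z|^4+|t||z|^2+|t|^2).$$

Set $z=\lambda\zeta$ and $t=\lambda^2\tau$ with $|\tau|=1$, and divide the two coordinates by $\lambda^2$ and $\lambda^3$. The family extends smoothly to $\lambda=0$, where it is $(\zeta^2+2\tau,\zeta^3+3\tau\zeta)$. This curve has a transverse double point at $(-\tau,0)$.

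By the implicit function theorem, the singular point of $u_{b,t}$ has first coordinate $-t+\lambda^3g(b,\lambda,\tau)$ with $g$ smooth. This is a $C^1$ function of $(b,t)$, with $t$-derivative $-\mathrm{id}$ at $t=0$. Hence $R_{J_b}$ is the graph of a function of the first coordinate, continuous jointly with $b$. Subtracting this function gives the trivialisation. ∎

We use Siebenmann's isotopy theorem [Sie, §6] in the following form. If a family of pairs with polyhedral local models is trivial near each point of a compact subset of one fibre, then it is trivial near that whole subset.

In particular, $(X_n,\Sigma_{J_b})$ is a bundle of pairs over the parameters that have no degenerate point. For every $b$, the complement of $\Sigma_{J_b}$ is connected, because $\Sigma_{J_b}$ is a locally flat surface outside a finite set.

### 3.4. Proof of Theorem 3.2

Fix a del Pezzo surface $c\in M_n$ without degenerate points, and let $T_c=X_n\setminus\Sigma_c$. Let $\Phi^{\rm alg}$ and $\Phi$ be the homotopy fibres at $c$ of $M_{n+1}\to M_n$ and $\mathcal T_n\to B_n$. There are maps
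$$T_c\to\Phi^{\rm alg}\to\Phi .$$

The space $\Phi$ is the pull-back of $\mathcal T_n$ to the contractible space of paths starting at $c$. A map $(D^k,\partial D^k)\to(\Phi,T_c)$ projects to a sphere in this path space, and that sphere bounds a ball. So the map factors through
$$T=\{(b,p)\in Q\times X_n:p\notin\Sigma_{J_b}\}$$
for a family over an open ball $Q$ of dimension $k+1$ containing $c$. Since $p\notin\Sigma_J$ is an open condition, we may take this family to be smooth and generic. The same description applies to $\Phi^{\rm alg}$.

For $n=4,5$, the map $T\to Q$ is a fibre bundle. Thus $T_c\simeq\Phi^{\rm alg}\simeq\Phi$. Induction and Lemma 3.3 give $M_5\simeq B_5$ and $M_6\simeq B_6$.

Now let $n=6,7$ and $k\le2$. A triple point or a tangency is a condition of real codimension two. Conditions at distinct points are independent, by the usual transversality for evaluation and 1-jet maps of distinct simple curves. Since $\dim Q\le3$, the parameters with a degenerate point form a closed submanifold $\Delta$ of codimension two. Each $b\in\Delta$ has just one degenerate point, which lies on at most three lines.

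We check the hypothesis of Lemma 2.4 at $b\in\Delta$. Choose an anticanonical union of lines $\Lambda_b$ that misses the degenerate point. For $n=6$, the lines through that point belong to at most 15 of the 45 triangles. For $n=7$, they belong to at most 3 of the 28 pairs. So such a choice exists.

By Proposition 3.4, the family of pairs is trivial on $U\times N$, where $U$ is a neighbourhood of $b$ and $N$ is a connected neighbourhood of $\Lambda_b$. Put $G=N\setminus\Sigma_{J_b}$. After shrinking $U$, the copy of $N$ over each $b'\in U$ is a neighbourhood of the corresponding union of lines $\Lambda_{b'}$.

If $b'\notin\Delta$, the triple $(X_n,\Sigma_{J_{b'}},\Lambda_{b'})$ is homeomorphic to the algebraic triple at $c$, because $Q\setminus\Delta$ is connected. There $\Lambda_c$ is the preimage of a hyperplane under the finite anticanonical map.

The Lefschetz theorem of Goresky–MacPherson [GM, Part II, §1.1] applies to a map with finite fibres from a smooth connected algebraic surface to projective space. It says that the preimage of a small neighbourhood of *any* hyperplane surjects on $\pi_1$. Applied to $T_c$, it shows that $\pi_1(G)\to\pi_1(T_{b'})$ is onto.

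Lemma 2.4 now shows that $T_c\to\Phi$ is 2-connected. Lemma 2.3, applied to generic discs in $M_n$, shows that $\Phi^{\rm alg}$ is connected and that $\pi_1(T_c)\to\pi_1(\Phi^{\rm alg})$ is onto. Hence $\Phi^{\rm alg}\to\Phi$ is 2-connected.

By induction $M_n\to B_n$ is 2-connected, so $M_{n+1}\to\mathcal T_n$ is 2-connected too. Lemma 3.3 completes the induction. This proves Theorem 3.2 and Theorem A. ∎

## 4. Milnor fibres

Type A is Wu's theorem, so we consider $D_n$ with $n\ge4$, and $E_6,E_7,E_8$.

Injectivity of $\rho$ is known. Dehn twists act on objects of the derived Fukaya category as spherical twists [Se2, §17]. By [BT, §3], a braid is determined by its action on $\bigoplus L_i$.

### 4.1. The models

Use coordinates $(\xi,y)$ on $\mathbb C^2\subset\mathbb{CP}^2$. Let $\ell$ be the line at infinity and $s=[0:1:0]$. We use the same letters for curves and their proper transforms.

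- **Type E.** Let $C$ be the closure of $y=\xi^3$, let $Y=\mathbb{CP}^2$, and let $D=C$.
- **Type D.** Let $C$ be the closure of $y=\xi^2$. Let $Y$ be the blow-up at $[1:0:0]$, with exceptional class $E_0$, and let $D=C\cup\ell$.

Identify $C\setminus s$ with $\mathbb C$ by $\xi$. For $x\in\mathbb C^n$, let $X_x$ be obtained from $Y$ by successively blowing up the points $x_1,\dots,x_n$ of $C$. The divisor $D$ is anticanonical, and the orthogonal complement of its components is the root lattice of the given type. The form $\Omega=d\xi\wedge dy/(y-\xi^j)$, with $j=3$ or $2$, is holomorphic off $D$. Its period on a root $\alpha$ is, up to a fixed factor,
$$\alpha(x)=\sum_{i\ge1}(\alpha\cdot E_i)\,x_i .$$

The family $X_x\setminus D$ is the classical simultaneous resolution of the semiuniversal deformation [Ty, KM]. In type D, the conic bundle $y$ identifies it with the resolution of
$$u^2-yv^2-2tv=\frac{t^2-\prod(x_i^2-y)}{y},\qquad t=\prod x_i .$$

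Let $\mathfrak h^{\rm reg}\subset\mathbb C^n$ be the complement of the root hyperplanes. Fix $X=X_{x^0}$ with $x^0\in\mathfrak h^{\rm reg}$. Then $D$ supports an ample divisor on $X$, and $W$ is the completion of $X\setminus D$. The two have equivalent groups $\mathrm{Symp}_c$ [Ev, §2]. The Liouville flow moves any closed exact Lagrangian into $X\setminus D$.

### 4.2. Structures and monodromy

We need the following notions for $X$, for $Y$, and for a few related pairs $(S,D)$. In each case $D$ supports an ample divisor, all its components contain a point $s$, and $D\setminus s$ is a disjoint union of smooth copies of $\mathbb C$. Fix a Kähler form $\omega$ on $S$ which equals $dd^c\varphi$ off $D$, with $\varphi$ exhausting and of finite type.

An *$S$-structure* is a closed tame almost complex four-manifold together with a holomorphic embedding of the union of $D$ and the germ of $S$ at $s$. We only consider structures joined to $S$ by a path. A structure is:

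- *straight* if this embedding extends holomorphically to a neighbourhood of $D$ in $S$;
- *exact* if some taming form is exact off $D$.

**Straightening.** In a compact family, the given embedding extends to a smooth embedding of a neighbourhood of $D$ that is complex linear along $D$. The choices form a contractible space. Indeed, up to homotopy a choice is an isomorphism of normal bundles on each component, prescribed near $s$.

Interpolation therefore makes the family straight by a $C^0$-small change, relative to a subfamily that is already straight. If $J$ is integrable near some marked points of $D\setminus s$, we can choose the extension holomorphic there. Then $J$ does not change near those points.

**Contracting.** Suppose a straight family contains embedded exceptional spheres, each meeting $D$ once transversally. Make $J$ standard near them without changing it near $D$, and contract them. The result is tame and integrable near $D$, so the operation can be repeated. At the end, straighten without changing $J$ near the image points. Blowing up again returns a $C^0$-small perturbation of the original family.

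**Lemma 4.1.** *Monodromy identifies homotopy classes of loops of exact $S$-structures, based at $S$, with $\pi_0\mathrm{Symp}_c(S\setminus D)$.*

*Proof.* Straighten a compact family, and choose taming forms $d\lambda_b$ off $D$. Choose $r$ so that all structures are standard on $\{\varphi\ge r\}$. Let $\chi$ be a cutoff equal to $1$ outside $\{\varphi\ge r+1\}$ and to $0$ on $\{\varphi\ge r+2\}$. Let $h$ be convex, constant below $r$, and of slope one above $r+1$. For small $\varepsilon$, the forms
$$\varepsilon\,d(\chi\lambda_b)+dd^c(h\circ\varphi)$$
tame the family and have primitives equal to $d^c\varphi$ near $D$. Such forms constitute a convex set. Moser's theorem then gives a bundle with structure group $\mathrm{Symp}_c(S\setminus D)$.

Conversely, such a bundle has a contractible space of fibrewise tame structures that are standard near $D$. These constructions are mutually inverse. ∎

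The family $X_x$ can be straightened over any ball in $\mathbb C^n$, which gives the usual trivialisation at infinity. Its monodromy over $\mathfrak h^{\rm reg}$ is thus the restriction of $\rho$ to the pure Artin group.

Call a simple sphere *interior* if it is disjoint from $D$. By adjunction it is embedded and its class is a root. The following holds for $X$-structures, for $Y$-structures, and at all intermediate stages.

> **(∗)** Let $A$ be a class, with $A\cdot\ell\le1$ in type D. Every component of a stable curve of class $A$ is interior or has $c_1>0$.

For curves not contained in $D$, this is positivity of intersection with $D$. In type E we have $c_1(C)>0$. In type D we have $c_1(\ell)=2$, and $C$ cannot occur because $\ell^2=0$ and $C\cdot\ell=2$. In particular, if there are no interior spheres, an exceptional class as in (∗) has an embedded representative.

**Lemma 4.2.** *An $X$-structure is exact if and only if it has no interior sphere.*

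*Proof.* Exactness excludes interior spheres. Conversely, if there are none, (∗) lets us apply Lemma 2.2 to every class $F$ in the Weyl orbit of $H-E_1$. The restrictions of these classes span $H^2(X\setminus D;\mathbb R)$ and sum to zero. So adding a suitable positive combination of the $\eta_F$ to a taming form makes it exact off $D$. ∎

**Lemma 4.3.** *Every loop of $Y$-structures based at $Y$ is null-homotopic.*

*Proof.* Straighten the loop. In type D, the class $E_0$ has an embedded representative by (∗), since the components of $D$ span $H_2(Y;\mathbb Q)$ and so there are no interior spheres. Contract it.

In type E, blow up twice at the cusp, so that the total transform of $C$ consists of three smooth curves through one point. The unique $J$-line tangent to the cusp becomes an exceptional sphere meeting this divisor once. Contract it.

In both cases we get a loop of structures for a pair with complement $\mathbb C\times\mathbb C^*$, together with a loop of points in a component $\mathbb C$ of $D\setminus s$. Since $H^2(\mathbb C\times\mathbb C^*)=0$, the structures are exact. Evans [Ev] proved that $\mathrm{Symp}_c(\mathbb C\times\mathbb C^*)$ is weakly contractible. So by Lemma 4.1 the loop extends to a straight family over a disc.

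Extend the loop of points over the disc and blow up. In type E, straighten once more and contract the two auxiliary curves. ∎

### 4.3. A family of nonlinear arrangements

Let $(J_b)_{b\in Q}$ be a family of tame structures on $Y$, standard near $D$. For $x\in\mathbb C^k$, let $X_{b,x}$ be the iterated blow-up. Define
$$T^k=\{(b,x)\in Q\times\mathbb C^k: X_{b,x}\text{ has no interior sphere}\},\qquad T=T^n .$$
Points of $T^k$ have distinct coordinates, and $T^k$ is invariant under permuting them.

Call a root *effective* if it is a sum of interior spheres. By (∗) and Gromov compactness, this is a closed condition on $(b,x)$. In particular $T^k$ is open.

Over a point of $T^{k-1}$, an interior sphere of the $k$-fold blow-up must meet $E_k$. The roots $\alpha$ with $\alpha\cdot E_k=1$ are the classes $A-E_k$, where $A$ is one of the following, with distinct indices in $\{1,\dots,k-1\}$:

- type D: $E_j$ or $H-E_0-E_j$;
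- type E: $E_j$, $\ H-E_i-E_j$, $\ 2H-E_{i_1}-\dots-E_{i_5}$, or $\ 3H-2E_j-E_{i_1}-\dots-E_{i_6}$.

Each such $A$ is represented by an embedded exceptional sphere, which meets $C$ at one point. This defines a smooth function $p_A:T^{k-1}\to\mathbb C$. The class $A-E_k$ is that of an interior sphere exactly when $x_k=p_A$.

There is just one root with $\alpha\cdot E_k>1$. It occurs in type $E_8$, for $k=8$:
$$\theta=3H-E_1-\dots-E_7-2E_8 .$$

**Lemma 4.4.** *For $A\ne A'$, the set $\{p_A=p_{A'}\}$ is negligible in $T^{k-1}$. The complement of $T^k$ is negligible in $Q\times\mathbb C^k$.*

*Proof.* If $A\cdot E_j=0$, then $p_A$ does not depend on $x_j$.

If $A\cdot E_j=1$, contracting $E_j$ turns $A$ into an embedded sphere of square zero. This sphere is a leaf of a local foliation that does not depend on $x_j$, and the leaf through $x_j$ meets $C$ again at $p_A$. A tangency of a leaf with $C$ has order two. Tangencies are therefore isolated and vary smoothly with the other parameters. Away from them, $x_j\mapsto p_A$ is a local diffeomorphism.

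We may assume $A\cdot A'>0$. Inspection of the list shows that, after possibly exchanging $A$ and $A'$, there is an index $j$ with $A\cdot E_j=1$ and either $A'\cdot E_j=0$ or $A'=E_j$. (Two distinct cubic classes have intersection number zero.) The first statement follows.

The second follows by induction, apart from the locus where $\theta$ is the class of a sphere. Off the diagonals, that locus is also a graph: use $x_1$ as the last coordinate, noting that $\theta\cdot E_1=1$. ∎

**Proposition 4.5.** *Let $Q$ be an open disc, and suppose the family extends to its closure and is standard over a smaller disc $U_0$. After an arbitrarily $C^0$-small change of the family, away from $D$ and $U_0$, the inclusion*
$$U_0\times\mathfrak h^{\rm reg}\subset T$$
*is surjective on $\pi_1$.*

*Proof.* Call a convex open set $V\subset\mathbb C^n$ *good over $U\subset Q$* if
$$\pi_1\big(T\cap(U''\times V)\big)\to\pi_1\big(T\cap(U'\times V)\big)$$
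is onto for all discs $U''\subset U'\subset U$.

**Step 1: it suffices that each $b\in Q$ have a neighbourhood $U$ such that the sets good over $U$ cover $\mathbb C^n$.**

Let $\widehat T\to T$ be a covering. A section over $T_{U''}$ extends uniquely over each $T\cap(U'\times V)$. These extensions agree on overlaps, which are connected by Lemma 4.4 and meet $T_{U''}$. So sections of $\widehat T$ form a locally constant sheaf on the disc $Q$.

Apply this to the covering defined by the image of $\pi_1(T_{U_0})$. It has a section over $T_{U_0}$, hence a global section, so it is trivial.

**Step 2: a criterion.** Let $V=V_1\times\dots\times V_n$ be a product of discs or planes. Suppose that:

- for every $k$, no $p_A$ takes a value in $\partial V_k$ on $T^{k-1}\cap(U\times V_1\times\dots\times V_{k-1})$;
- $\theta$ is nowhere effective on $U\times V$.

By connectedness, each $p_A$ then stays inside $V_k$ or stays outside it. The fibres of the successive forgetful maps are punctured copies of $V_k$, and these maps are bundles outside a negligible set. Lemma 2.3 and induction on $k$ show that $V$ is good over $U$.

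For every type except $E_8$ we may take $V=\mathbb C^n$, and the proof is complete. From now on the type is $E_8$. We may apply the criterion in any ordering of the coordinates.

**Step 3: points at infinity.** There is a constant $c_0$ such that
$$|\alpha(x)|\le c_0\quad\text{whenever $\alpha$ is effective on }X_{b,x}.\tag{1}$$
Indeed, $\Omega$ vanishes on a holomorphic curve over the region near $D$ where $J_b$ is standard. On the rest of $Y$, the form $\Omega$ is bounded and the curve has bounded area.

So each $p_A$ differs from a linear function by at most $c_0$. Given any centre $x$, choose the radii of $V_1,\dots,V_8$ successively. Once the first $k-1$ radii are bounded, the values of the finitely many $p_A$ lie in finitely many discs of bounded size. A circle of bounded radius about $x_k$ avoids them all. The first condition of Step 2 can thus be met over all of $Q$, with radii bounded independently of $x$.

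If $x_i$ is placed last, the period of $\theta$ is $x_i+\sum_jx_j$. These eight linear forms are independent. For $|x|$ large one of them is large, and (1) gives the second condition. Hence sets good over $Q$ cover the complement of a compact subset of $\mathbb C^8$.

By compactness, it remains to find for each $(b,x)$ a neighbourhood of $x$ that is good over some neighbourhood of $b$.

**Step 4: points where $\theta$ is not effective in some ordering.** Fix that ordering. For fixed $(b,x_1,\dots,x_{k-1})$, the root $A-E_k$ is effective for only finitely many values of $x_k$, because $x_k$ must then lie on an exceptional sphere of the preceding blow-up. Effectivity is a closed condition. So we can satisfy Step 2 by choosing $V_8,V_7,\dots,V_1$ and finally $U$, each sufficiently small in turn.

**Step 5: the remaining points are flexes.** Suppose $\theta$ is effective in every ordering. The interior spheres form a system of simple roots for the lattice they span. So every root of that lattice is effective up to sign.

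Suppose $x_i\ne x_j$, and let $e,e'$ be the last exceptional curves over these points. Both $-K-e$ and $-K-e'$ are effective. Hence $\pm(e-e')$ is a sum of interior spheres of degree zero. This is impossible, since such a sphere lies over a single point of $Y$ and its class is a difference of two exceptional classes over that point. Thus $x=(a,\dots,a)$.

The span of the interior spheres now contains $\theta$ and all $E_i-E_j$. These generate a sublattice $A_8$ of index three in $E_8$.

Suppose the span is exactly $A_8$. Then the complement of the chain of spheres has first homology $\mathbb Z/3$. Remove a convex neighbourhood of the chain [PS] and take the triple cover. Its boundary components are links of type A singularities, so it can be filled to a closed symplectic manifold.

A simply connected neighbourhood of $C$ contains a smooth torus of square one. The cover therefore contains three disjoint such tori, and has $b^+\ge3$. This contradicts Taubes's nonvanishing theorem [Ta] and the Seiberg–Witten adjunction inequality.

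So the span is $E_8$, and $H-E_1-E_2-E_3$ is effective. Thus there is a *flex line*: a $J_b$-line that meets $C$ only at $a$.

**Step 6: the flex.** Put $w=y-\xi^3$. Near $a$, a flex line is a holomorphic graph $w=f(\xi)$ with $f(a)=f'(a)=f''(a)=0$ and $f'''(a)\ne0$.

The linearisation of these three equations, in the line and the point $a$, is invertible. A nonzero infinitesimal deformation of a line has just one zero, counted with multiplicity, so the first two equations fix the line. The third then fixes $a$.

By (1), $a$ is bounded. The flex lines therefore form a finite covering of $Q$. It has degree one over $U_0$, so there is a unique flex line $l_b$ for each $b$, and it depends smoothly on $b$.

Choose a family of embeddings $\psi_b$ of a neighbourhood of the standard line $\{y=0\}$, equal to the identity over $U_0$. We require $\psi_b$ to map that line biholomorphically to $l_b$, and to be complex linear along it. We also require $\psi_b$ to be holomorphic near the origin, of the form
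$$(\xi,w)\mapsto\big(h_b(\xi),\,w\,g_b(\xi)\big),\qquad g_b(\xi)=-f_b(h_b(\xi))/\xi^3 ,$$
where $h_b(0)$ is the flex point. Thus $\psi_b$ takes the germ of $C$ into $C$.

Interpolate $J_b$ with the push-forward of the standard structure near $l_b$. This does not change $J_b$ near $C$, and $l_b$ remains the flex line. It is the change allowed in the statement, and Steps 1–5 apply to the new family.

For parameters close to the flex configuration, all interior spheres lie over a small neighbourhood of $l_b$, by Gromov compactness. The same is true in the algebraic family. So, locally, the complement of $T$ is the union of the smooth hypersurfaces
$$\alpha\big(h_b^{-1}(x_1),\dots,h_b^{-1}(x_8)\big)=0 .$$
Choose a linear direction in $\mathbb C^8$ transverse to all of them. In a suitable small product neighbourhood they are pairwise transverse graphs in that direction. By Lemma 2.3, this neighbourhood is good. ∎

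### 4.4. Proof of Theorem B(1)

A compactly supported symplectomorphism acts trivially on the discriminant group of the root lattice $H_2(W)$. So it acts by an element of the Weyl group. After composing with standard twists, we may assume that it acts trivially on $H_2(X)$.

By Lemma 4.1 it is the monodromy of a loop of exact $X$-structures. Contract $E_1,\dots,E_n$ along this loop. By Lemma 4.3, the resulting loop of $Y$-structures extends to a straight family over a disc $Q$, which we take to be standard near the base point.

Up to a small perturbation, the original loop is now a loop in $T$. By Lemma 4.2, $T$ parametrises exact structures. By Proposition 4.5, the loop is homotopic to one in $\mathfrak h^{\rm reg}$. Its monodromy therefore lies in the image of $\rho$. ∎

### 4.5. Proof of Theorem B(2)

By Ritter [Ri], every closed connected exact Lagrangian in $W$ is a sphere. By part (1), it suffices to show that $\mathrm{Symp}_c(X\setminus D)$ acts transitively on Lagrangian spheres $L\subset X\setminus D$.

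**Replacing $L$ by a node.** For $\tau\ge0$, give the quadric $N_\tau=\{z_1^2+z_2^2+z_3^2=\tau^2\}$ the form $dd^c(|z|^2+\tau^2)^{1/2}$. Then $N_0$ is the flat orbifold $\mathbb C^2/\pm1$. The usual symplectomorphisms $N_\tau\cong T^*S^2$ converge, off the zero section, to a symplectomorphism $N_0\setminus0\cong T^*S^2\setminus S^2$. Collapsing $L$ in a Weinstein chart thus gives a symplectic orbifold $\overline X_L$.

Choose $\omega$-tame structures that are standard near $D$ and modelled on $N_\tau$ near $L$, depending smoothly on $\tau\ge0$ away from $L$. Simultaneous resolution gives a path of straight $X$-structures from $X$ to the resolution $X_L$ of $\overline X_L$. The endpoint is tame, by gluing in a small Eguchi–Hanson form.

By exactness, the only interior sphere along this path is the exceptional $(-2)$-sphere $e\subset X_L$. The Weyl group is transitive on roots. So after applying standard twists we may assume $[e]=E_{n-1}-E_n$.

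**Deforming to an algebraic surface.** The class $E_n$ is embedded along the whole path. At the endpoint, a stable representative has the form $B+me$ by (∗), and $B^2=-1-2m-2m^2\ge-1$ forces $m=0$.

Contract $E_n$. No interior sphere remains, so we can then contract $E_1,\dots,E_{n-1}$. At the endpoint, $J$ is already integrable near $e$, and we make no change there. We obtain a straight path $(J_b)$ on $Y$ starting at the standard structure. Up to a small perturbation away from $e$, the structure $X_L$ is $X_{1,x}$ for some $x$ with $x_{n-1}=x_n$.

In $[0,1]\times\{x_{n-1}=x_n\}$, the locus with a second interior sphere is negligible by Lemma 4.4. Indeed, over $T^{n-1}$ such a sphere forces $p_A=p_{E_{n-1}}$ for some $A\ne E_{n-1}$. The class $\theta$ is excluded, because $\theta\cdot[e]=-1$.

We can therefore join $X_L$ to one fixed algebraic surface through structures that are integrable near $e$ and have no other interior sphere.

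**Returning to symplectic forms.** Along this path, Lemma 2.2 applies to those $F$ in the Weyl orbit of $H-E_1$ that satisfy $F\cdot e\ge0$. Every member of the orbit agrees modulo $[e]$ with one of these, by reflection in $[e]$. Hence they positively span $H^2(X\setminus D;\mathbb R)/\langle[e]\rangle$. As in Lemma 4.2, we obtain taming forms that are exact off $D\cup e$.

Contract $e$ by Lemma 2.1(b). The resulting orbifold forms are exact off $D$, since the link of the node is a rational homology sphere. The cutoff and Moser argument of Lemma 4.1 now applies to this path of orbifolds.

So for any two spheres $L,L'$ there is a symplectomorphism $\overline X_L\to\overline X_{L'}$ equal to the identity near $D$. Its germ at the node lifts to an odd symplectic germ of $\mathbb C^2$. Rescaling and connectedness of $\mathrm{Sp}(4,\mathbb R)$ join this germ to the identity through odd germs. Cutting off the corresponding even Hamiltonian makes the symplectomorphism the identity in the chosen charts near the node.

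It then extends across the zero sections to an element of $\mathrm{Symp}_c(X\setminus D)$ taking $L$ to $L'$. ∎

## References

[ACT] D. Allcock, J. Carlson, D. Toledo, *Orthogonal complex hyperbolic arrangements*, Contemp. Math. 312 (2002).

[AKP] S. Anjos, J. Kędra, M. Pinsonnault, *Embeddings of symplectic balls into the complex projective plane*, arXiv:2307.00556.

[BLW] M. S. Borman, T.-J. Li, W. Wu, *Spherical Lagrangians via ball packings and symplectic cutting*, Selecta Math. 20 (2014).

[BT] C. Brav, H. Thomas, *Braid groups and Kleinian singularities*, Math. Ann. 351 (2011).

[DI] D. Dugger, D. Isaksen, *Topological hypercovers and $\mathbb A^1$-realizations*, Math. Z. 246 (2004).

[Ev] J. D. Evans, *Symplectic mapping class groups of some Stein and rational surfaces*, J. Symplectic Geom. 9 (2011).

[GM] M. Goresky, R. MacPherson, *Stratified Morse Theory*, Springer, 1988.

[IS1] S. Ivashkovich, V. Shevchishin, *Structure of the moduli space in a neighborhood of a cusp-curve and meromorphic hulls*, Invent. Math. 136 (1999).

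[IS2] S. Ivashkovich, V. Shevchishin, *Gromov compactness theorem for J-complex curves with boundary*, Int. Math. Res. Not. (2000).

[KM] S. Katz, D. Morrison, *Gorenstein threefold singularities with small resolutions via invariant theory for Weyl groups*, J. Algebraic Geom. 1 (1992).

[KS] M. Khovanov, P. Seidel, *Quivers, Floer cohomology, and braid group actions*, J. Amer. Math. Soc. 15 (2002).

[LL] T.-J. Li, A.-K. Liu, *Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$*, J. Differential Geom. 58 (2001).

[LLW] J. Li, T.-J. Li, W. Wu, *Symplectic Torelli groups of rational surfaces*, arXiv:2212.01873.

[Lo] E. Looijenga, *Artin groups and the fundamental groups of some moduli spaces*, J. Topol. 1 (2008).

[Mc] D. McDuff, *From symplectic deformation to isotopy*, in Topics in Symplectic 4-Manifolds, Int. Press, 1998.

[MS] D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, 2nd ed., AMS, 2012.

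[No] M. Nori, *Zariski's conjecture and related problems*, Ann. Sci. École Norm. Sup. 16 (1983).

[PS] H. Park, A. Stipsicz, *Symplectic 4-manifolds via symplectic surgery on complex surface singularities*, Bull. Korean Math. Soc. 52 (2015).

[Ri] A. Ritter, *Deformations of symplectic cohomology and exact Lagrangians in ALE spaces*, Geom. Funct. Anal. 20 (2010).

[Se1] P. Seidel, *Lectures on four-dimensional Dehn twists*, Lecture Notes in Math. 1938, Springer, 2008.

[Se2] P. Seidel, *Fukaya Categories and Picard–Lefschetz Theory*, EMS, 2008.

[Sie] L. Siebenmann, *Deformation of homeomorphisms on stratified sets*, Comment. Math. Helv. 47 (1972).

[Sik] J.-C. Sikorav, *The gluing construction for normally generic J-holomorphic curves*, Fields Inst. Commun. 35 (2003).

[Ta] C. Taubes, *The Seiberg–Witten invariants and symplectic forms*, Math. Res. Lett. 1 (1994).

[Ty] G. Tyurina, *Resolution of singularities of flat deformations of rational double points*, Funct. Anal. Appl. 4 (1970).

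[We] C. Wendl, *Automatic transversality and orbifolds of punctured holomorphic curves in dimension four*, Comment. Math. Helv. 85 (2010).

[Wu] W. Wu, *Exact Lagrangians in $A_n$-surface singularities*, Math. Ann. 359 (2014).
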